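# The simple groups E₇(p) are Galois groups over ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime p ≥ 5 we construct a rationally rigid triple of conjugacy classes in the finite simple group E₇(p). Hence E₇(p) is the Galois group of a regular extension of ℚ(z), and in particular a Galois group over ℚ. The triple belongs to an eight-parameter family of rigid triples in the algebraic group, analogous to the hypergeometric triples in GLₙ.

## 1. Introduction

Let G be the simply connected algebraic group of type E₇. For an odd prime p, write E₇(p) = G(𝔽ₚ)/{±1} for the finite simple group.

### Previous results

The following exceptional simple groups are known to be Galois groups over ℚ.

- G₂(p) for p ≥ 5, by Feit–Fong [FF] and Thompson [Th].
- F₄(p), E₆(p), ²E₆(p) and E₈(p) under congruence conditions on p, by Malle [Ma], [MM, §II.8].
- E₈(p) for large p by Yun [Yu], and for all p ≥ 7 by Guralnick–Malle [GM].
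- F₄(p) for all p ≥ 5, by Guralnick–Lübeck–Yu [GLY].

In type E₇ there are realizations over abelian extensions of ℚ [MM, Chapter II]. Yun [Yu] also constructed Galois representations with Zariski dense image in the adjoint group. Neither gives the simple group over ℚ. Guralnick and Malle [GM, §1] point out the obstacle to their method: the regular unipotent class splits into two classes in E₇(p), and these are never rational. To my knowledge, no simple group of type E₇ has previously been realized over ℚ.

### New results

**Theorem A.** *For every prime p ≥ 5, the simple group E₇(p) has a rigid triple of rational conjugacy classes. Hence it is the Galois group of a regular extension of ℚ(z), and it occurs as a Galois group over every number field.*

This covers all good primes, as do the best results for F₄ and E₈. The primes 2 and 3 are not treated.

The geometric input is an analogue for E₇ of Levelt's theorem on hypergeometric groups [Le]. Let V be the 56-dimensional module of G. Let λ be the fundamental cocharacter of the branch node of the Dynkin diagram.

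**Theorem B.** *Work over an algebraically closed field k of characteristic different from 2 and 3. Let t ∈ k^× satisfy t^j ≠ 1 for 1 ≤ j ≤ 4. Let σ ∈ G be semisimple, with none of 1, t, t⁻¹ as an eigenvalue on V. Consider the pairs (s, r) such that s is conjugate to λ(t), r is a root element, and the semisimple part of sr is conjugate to σ.*

*These pairs form exactly one G-orbit. For each such pair, sr is regular, and ⟨s, r⟩ has finite centralizer and lies in no proper parabolic subgroup.*

### Method

Our argument has parallels with Lusztig's proof [Lu] that the regular homomorphisms from the alternating group 𝒜₅ to E₈ are all conjugate. He takes three classes whose dimensions add up to 2 dim G. The orbits of triples with product 1 are then closed and of equal dimension, and he finds their number by a count. In doing so he tracks how geometric classes split over 𝔽_q under the isogeny G → G_ad. In type E₇, the centre of G is cancelled by the disconnected centralizer of the involution of type A₇ [Lu, 4.5–4.6].

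Two of his three centralizer types for E₇, namely A₃A₂A₁ and A₇, also occur here, and we allow unipotent parts. Our triple consists of:

- an element s of order 6 with centralizer of type A₃A₂A₁;
- a root element r;
- a regular element (sr)⁻¹ whose semisimple part has centralizer of type A₇.

The class dimensions are 106 + 34 + 126 = 2·133. Lusztig's count uses Deligne–Lusztig characters and computer-checked inequalities. Ours is a graded dimension count that can be done by hand (§§3–4). Generation is proved in §6. In §7 a spinor norm calculation shows that the element of type A₇ cancels the centre over 𝔽ₚ itself. Spinor norms play a related role in Zywina's work on orthogonal groups [Zy].

## 2. Quoted results and notation

Throughout, k is algebraically closed of characteristic different from 2 and 3, and 𝔤 = Lie G. We use standard structure theory, Lang's theorem, basic geometric invariant theory, and the following results.

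**(R1) Steinberg** [St1, St2]. Centralizers of semisimple elements of G are connected. Weyl-invariant regular functions on a maximal torus extend to class functions on G. The characters χ₁, …, χ₇ of the fundamental Weyl modules freely generate the algebra of class functions. Two elements have the same values χᵢ if and only if their semisimple parts are conjugate.

**(R2) Separability** [BMRT, Theorem 1.2]. For every closed subgroup H of G, we have Lie Z_G(H) = 𝔤^H.

**(R3) Scott's inequality** [Sc]. Suppose g₁g₂g₃ = 1 in GL(E), and ⟨g₁, g₂⟩ fixes no nonzero vector in E or E\*. Then Σ rank(gᵢ − 1) ≥ 2 dim E.

**(R4) Maximal subgroups** [LS, Corollary 2]. A maximal closed subgroup of G of positive dimension is either parabolic, or has reductive identity component of one of the types

A₁D₆, A₂A₅, A₁³D₄, A₁⁷, A₁F₄, G₂C₃, A₁G₂, A₁A₁, T₇, A₁, A₂, D₄, E₆T₁, A₇.

Here A₇ is SL₈/{±1}, and D₄ is its subgroup SO₈/{±1}.

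**(R5) Rigidity criterion** of Belyi, Fried, Matzat and Thompson [Se, Theorem 8.1.1]. Let S be a finite group with trivial centre, and let C₁, C₂, C₃ be rational classes. Suppose the triples in C₁ × C₂ × C₃ with product 1 generate S and form exactly one S-orbit. Then S is the Galois group of a regular extension of ℚ(z).

### Coordinates

Fix a maximal torus T and identify roots with coroots. Take orthonormal vectors ε₁, …, ε₆, and a vector α orthogonal to them with (α, α) = 2. The roots are

±α,  ±εᵢ ± εⱼ,  ½(±ε₁ ± ⋯ ± ε₆ ± α),

with an even number of minus signs on the εᵢ in the last expression. The weights of V are

±εᵢ ± α/2,  ½(±ε₁ ± ⋯ ± ε₆),

with an odd number of minus signs in the last expression. We may take

λ = 2(ε₄ + ε₅ + ε₆).

The weight spaces of λ have the following dimensions.

| j | 0 | ±1 | ±2 | ±3 | ±4 |
|---|---|---|---|---|---|
| dim 𝔤ⱼ | 27 | 24 | 18 | 8 | 3 |
| dim Vⱼ | 12 | 12 | 6 | 4 | 0 |

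Let L be the centralizer of λ. For t as in Theorem B, (R1) gives Z_G(λ(t)) = L.

The group K = Z_G(λ(−1)) is a central product Spin(W)·SL₂. Here W is the 12-dimensional orthogonal space with weights ±εᵢ, and SL₂ has roots ±α. We have V = (W ⊗ k²) ⊕ V_odd, and SL₂ acts trivially on V_odd.

Write W = W₁ ⊥ W₂, where W₁ has weights ±ε₁, ±ε₂, ±ε₃. Then W₂ = Π⁺ ⊕ Π⁻, where Π^± are isotropic of λ-weight ±2.

Let Σᵢ be the half-spin module of Spin(Wᵢ) ≅ SL₄ whose weights have an odd number of minus signs. On Σ₂ the weights of λ are 1, 1, 1, −3. Let Σ₂′ be the subspace of weight 1. Then

(2.1) V₀ = W₁ ⊗ k²,  V₁ = Σ₁\* ⊗ Σ₂′,  V₋₁ = V₁\*.

The group L is generated by SL₂, Spin(W₁) and the subgroup S(GL₃ × GL₁) of SL(Σ₂).

For e ∈ 𝔤 we use the following notation.

- e₀ is the component of e in 𝔤₀.
- X = X(e) ∈ 𝔰𝔬(W) and Y = Y(e) ∈ 𝔰𝔩₂ are its components in Lie K.
- A: W₁ → W₁, B: W₂ → W₁ and D: W₂ → W₂ are blocks of X.
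- M is the 4×4 matrix of D acting on Σ₂, and N is its 3×3 block on Σ₂′.

### Root elements

Let O ⊂ 𝔤 be the orbit of a root vector. It has dimension 34, and its closure is the cone Ō = O ∪ {0}. Regard G as a subgroup of GL(V). Each e ∈ O has square zero and rank 12 on V, and the root elements of G are the elements 1 + e.

The G-module 𝔤 is irreducible. Let κ be its invariant form, normalized by κ(e_α, e₋α) = 1. For e ∈ O, the map ad e has rank 34, and

(2.2) Ad(1 + e) = 1 + ad e + ½(ad e)²,  (ad e)²x = −2κ(e, x)e.

Call e, f ∈ O *opposite* if κ(e, f) ≠ 0. By the Bruhat decomposition, the pair of lines (ke, kf) is then conjugate to (ke_α, ke₋α). So 1 + ke and 1 + kf generate a root SL₂.

## 3. Invariants of the minimal orbit

**Proposition 3.1.** *There is a K-invariant quadratic form q with X² = q·1 and Y² = q·1 on Ō. The algebra k[Ō]^L is freely generated by q and the nonconstant coefficients of the characteristic polynomials of M and N. The degrees of these generators are*

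1, 2, 2, 2, 3, 3, 4.

*Proof.* **Step 1: a dense orbit.** Put β = ½(ε₁ + ⋯ + ε₆ + α) and

e⋆ = h_β + e_β − e₋β.

This is a nonzero nilpotent element of the root 𝔰𝔩₂ for β, so e⋆ ∈ O. Its component in Lie K is h_β. Thus X(e⋆) acts by ±½ on the weight spaces ±εᵢ, and Y(e⋆) has eigenvalues ±½.

We have Z_K(h_β) = T·SL₆, where SL₆ has roots εᵢ − εⱼ. This SL₆ fixes e⋆, and T moves e⋆ through the character β. So K·e⋆ has dimension 69 − 36 = 33.

The function q = −det Y is constant on K·e⋆ but not on k^×e⋆. Hence Ω = K·k^×e⋆ is dense in Ō. On Ω, and therefore on Ō,

X² = q·1,  Y² = q·1,  Pf X = c·q³

for a constant c ≠ 0. The first equation gives

(3.1) AB + BD = 0,  (Bw, Bw′) = (w, (D² − q)w′) for w, w′ ∈ W₂.

**Step 2: a section.** Choose an isomorphism ι: W₂ → W₁ that multiplies the form by −1. Define J ∈ 𝔰𝔬(W) by Jw = ιw and Jιw = w for w ∈ W₂. Its eigenspaces Λ^± = {w ± ιw} are maximal isotropic.

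Composing ι with a reflection if necessary, we may assume that J is SO(W)-conjugate to X(2e⋆). So J = X(e⁺) for some e⁺ ∈ Ω.

Let 𝔫 = {Z ∈ 𝔰𝔬(W) : ZW ⊂ Λ⁺, ZΛ⁺ = 0}. Since Λ⁺ projects isomorphically onto W₂, each D ∈ 𝔰𝔬(W₂) is the W₂-block of a unique Z_D ∈ 𝔫. The unipotent group 1 + 𝔫 lifts isomorphically to Spin(W), and (1 + Z)J(1 − Z) = J − 2Z. Therefore

e(y, D) = y·(1 − Z_D/2y)·e⁺

defines a morphism k^× × 𝔰𝔬(W₂) → Ω with X(e(y, D)) = yJ + Z_D. At this point q = y² and the W₂-block is D.

**Step 3: generic fibres.** We show that if e, e′ ∈ Ω have the same (q, D), with D² − q invertible, then they are conjugate under Spin(W₁)·SL₂.

By (3.1), B is invertible and determined up to O(W₁), and B determines A. So X(e′) = aX(e)a⁻¹ for some a ∈ O(W₁). The two Pfaffians are equal and nonzero, so det a = 1. We may therefore assume X(e′) = X(e).

It remains to show that e′ ∈ SL₂·e. Since SL₂ is normal in K, we may assume e ∈ k^×e⋆. Then e′ ∈ K·(±e), because q(e′) = q(e).

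A representative of −1 in the Weyl group of K sends e⋆ to a nilpotent element −h_β + be_β + b′e₋β, which is T-conjugate to −e⋆. So e′ = ge with g ∈ K. As g centralizes X(e⋆), it lies in SL₂·T·SL₆. Finally, (α, β) = 1 implies T·e⋆ = α^∨(k^×)·e⋆. Thus e′ ∈ SL₂·e.

**Step 4: the divisor q = 0.** For i = 1, 2, 3 put

βᵢ = ε_{2i−1} + ε_{2i} − ½(ε₁ + ⋯ + ε₆) + α/2.

These are orthogonal roots with (βᵢ, α) = 1. Apply one root element for each βᵢ to e₋α. The result e♭ ∈ O is a sum of nonzero root vectors for the eight roots −α + Σ_{i∈I} βᵢ, where I ⊂ {1, 2, 3}. Hence X(e♭) is a sum of nonzero root vectors for

−ε₁ − ε₂,  −ε₃ − ε₄,  −ε₅ − ε₆.

So q(e♭) = 0, and X(e♭) is SO(W)-conjugate to an element of 𝔫 of rank 6. All such elements are conjugate under GL(Λ⁺), and they include Z_D for every invertible D. Thus (q, D) takes on O every value (0, D) with D invertible.

**Step 5: invariants of Spin(W₁)·SL₂.** Let f ∈ k[Ō] be invariant under this group. By Step 3, the function f(e(y, D)) is even in y and determines f on a dense set. So qⁿf = Φ(q, D) for some polynomial Φ and some n ≥ 0, which we take minimal.

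If n > 0, then Step 4 gives Φ(0, D) = 0 for all invertible D. Then q divides Φ, contradicting minimality. So f is a polynomial in q and the entries of D. By Step 2, the map (q, D): Ō → k × 𝔰𝔬(W₂) is dominant.

**Step 6: invariants of GL₃.** This step is classical. Write

$$M=\begin{pmatrix}N&v\\ v'&-\operatorname{tr}N\end{pmatrix}.$$

On a dense open set, v is a cyclic vector for N. Conjugating by GL₃, we can then make N a companion matrix and v the first basis vector. On the slice of such matrices,

det(z − M) = (z + tr N) det(z − N) − v′ adj(z − N) v,

and the entries of adj(z − N)v are monic in z, of degrees 2, 1, 0. So the coefficients of the two characteristic polynomials are coordinates on the slice. They therefore freely generate the GL₃-invariants. Their degrees are 2, 3, 4 and 1, 2, 3. ∎

Let ±x₁, ±x₂, ±x₃ be the eigenvalues of D on W₂, and let n₁, n₂, n₃ be those of N. Define two L-invariant polynomials on Ō:

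P₀ = ∏ᵢ (xᵢ² − q),  P₁ = ∏ⱼ det(nⱼ − M).

By Step 2, P₀P₁ is not identically zero.

**Lemma 3.2.** *For e ∈ Ō, the eigenvalues of A are also ±x₁, ±x₂, ±x₃. Moreover det(e₀ | V₀) = P₀² and det(e₀ | V_{±1}) = P₁.*

*Proof.* The block B is invertible on a dense set. There A is similar to −D by (3.1), which proves the first claim.

Normalize the Pfaffians of A and D to be ε₁ε₂ε₃ and ε₄ε₅ε₆ on Lie T. They agree up to a constant sign, since Ō is irreducible. Evaluation at e⋆ shows that the sign is +. Hence A on Σ₁ has the same characteristic polynomial as M. The determinant formulas now follow from (2.1) and Y² = q. ∎

## 4. Proof of Theorem B

Put s = λ(t). The G-orbits of pairs in Theorem B correspond to the L-orbits of those e ∈ O for which s(1 + e) has the prescribed semisimple class.

**Lemma 4.1.** *For e ∈ Ō and j ∈ {0, 1, −1},*

$$\det\bigl(t^j-s(1+e)\mid V\bigr)=t^{12j}\,\det(e_0\mid V_j)\prod_{l\ne j}(t^j-t^l)^{\dim V_l}.$$

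*In particular, P₀(e)P₁(e) ≠ 0 if and only if none of 1, t, t⁻¹ is an eigenvalue of s(1 + e) on V.*

*Proof.* In a weight basis, expand det((t^j − s) − se) in principal minors of se. The diagonal matrix t^j − s vanishes on Vⱼ, so a contributing minor must contain all 12 indices of Vⱼ. As se has rank at most 12, it can contain no others. This gives the formula. The product over l is nonzero because |j − l| ≤ 4. ∎

**Lemma 4.2.** *Suppose P₀(e)P₁(e) ≠ 0, and put r = 1 + e and Γ = ⟨s, r⟩. Then:*

1. *L·e is closed and Z_G(Γ) is finite;*
2. *Γ lies in no proper parabolic subgroup;*
3. *𝔤^Γ = 0 and sr is regular.*

*Proof.* We first show that no nontrivial cocharacter ν of L fixes e. Suppose ν fixes e. After L-conjugation, write ν = a + b + cα, with a in the real span of ε₁, ε₂, ε₃ and b = b₄ε₄ + b₅ε₅ + b₆ε₆.

By Lemma 3.2, e maps both V₀ and V₁ isomorphically onto eV. So ν has the same weights on these three spaces. Let Q be the sum of the squares of these weights.

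The weights on V₀ sum to 0, and those on V₁ sum to 2(b₄ + b₅ + b₆). Hence b₄ + b₅ + b₆ = 0. Computing Q on V₀ and on V₁ now gives

Q = 4|a|² + 12c²,  Q = 3|a|² + 4|b|².

The pair (ke, ν) is G-conjugate to a pair (ke_α, ν′), with ν′ a cocharacter of T orthogonal to α. The weights of e_αV are ±εᵢ + α/2. So Q = 2|ν′|² = 2|ν|², and

Q = 2|a|² + 2|b|² + 4c² ≤ Q/3 + Q/2.

Thus Q = 0 and ν = 0.

Now suppose lim_{z→0} ν(z)·e exists for a cocharacter ν of L. The limit is fixed by ν and has the same values of P₀ and P₁, so ν = 0. By the Hilbert–Mumford criterion, L·e is closed and the stabilizer L_e = Z_G(Γ) is finite. This proves (1).

Suppose Γ lies in a proper parabolic subgroup. That subgroup has a maximal torus containing s, so it is defined by a nontrivial cocharacter ν of L. Since it contains 1 + e, the limit above exists. This contradiction proves (2).

By (R2), applied to the closure of Γ, we have 𝔤^Γ = 0. Since 𝔤 is self-dual, (R3) gives

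106 + 34 + rank(Ad(sr) − 1) ≥ 266.

Hence dim Z_G(sr) ≤ 7, which proves (3). ∎

**Proposition 4.3.** *The seven functions φᵢ(e) = χᵢ(s(1 + e)) freely generate k[Ō]^L.*

*Proof.* Choose e as in Lemma 4.2. Since 𝔤^Γ = 0 and 𝔤 is self-dual,

(Ad s − 1)𝔤 + (Ad r − 1)𝔤 = 𝔤.

So multiplication from the product of the classes of s and r to G has surjective differential at (s, r), and is dominant. By (R1), the φᵢ are algebraically independent.

Let aᵢ be the pairing of the i-th fundamental weight with the highest coroot. On the i-th fundamental Weyl module, a coroot has weights between −aᵢ and aᵢ. Also aᵢ ≤ 4, so aᵢ! is invertible in k. Thus 1 + e acts on this module as Σ_{j≤aᵢ} e^j/j!, and deg φᵢ ≤ aᵢ.

The numbers aᵢ are the coefficients of the highest root:

2, 2, 3, 4, 3, 2, 1.

These are exactly the degrees in Proposition 3.1. For each n, the monomials ∏φᵢ^{mᵢ} with Σaᵢmᵢ ≤ n are linearly independent invariants of degree at most n. By Proposition 3.1, their number equals the dimension of the space of all invariants of degree at most n. So they span that space. ∎

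Thus φ = (φ₁, …, φ₇): Ō → 𝔸⁷ is the categorical quotient by L. It is surjective, and each fibre contains exactly one closed orbit.

Consider the fibre over (χ₁(σ), …, χ₇(σ)). By Lemma 4.1, all its points satisfy P₀P₁ ≠ 0, so in particular they are nonzero. By Lemma 4.2, all its orbits are closed. The fibre is therefore a single L-orbit. Together with Lemma 4.2, this proves Theorem B. ∎

## 5. The triple

From now on k is an algebraic closure of 𝔽ₚ with p ≥ 5. Let t be a primitive sixth root of unity, so t² = t − 1. Let i = √−1 and let σ₀ be the value at i of the cocharacter λ + α.

The weights of λ + α on V are odd. So σ₀² = −1, and σ₀ has characteristic polynomial (z² + 1)²⁸ on V. The roots whose pairing with λ + α is divisible by 4 form a system of type A₇. Hence Z_G(σ₀) ≅ SL₈/{±1}, with centre ⟨σ₀⟩, and tr(σ₀ | 𝔤) = 63 − 70 = −7.

Theorem B applies to t and σ₀. The standard Frobenius map sends each of λ(t) and σ₀ to itself or its inverse. Since −1 lies in the Weyl group, it preserves their classes, and hence the orbit in Theorem B. By Lang's theorem this orbit has an 𝔽ₚ-point.

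After conjugating the Frobenius map, we obtain a Frobenius map F with G^F ≅ G(𝔽ₚ), and elements

s = λ(t),  r = 1 + e,  h = sr = σu  in G^F.

Here σu is the Jordan decomposition, σ is conjugate to σ₀, and u is regular unipotent in Z_G(σ). Put Γ = ⟨s, r⟩. We write s·e for Ad(s)e.

**Proposition 5.1.** *For this e,*

κ(e, s·e) = 1,  P₁(e) = 2⁻⁶·3⁻¹⁰,  P₀(e) = 2¹⁰/27.

*Proof.* **The value of κ.** The table in §2 gives tr(s | V) = 10 and tr(s | 𝔤) = 14. Since tr(h | V) = 0, we get tr(se | V) = −10.

The linear forms x ↦ tr(sx | V) and x ↦ tr(Ad s ∘ ad x | 𝔤) are L-invariant. They are proportional by Proposition 3.1. At x = dλ(1) their values are 24(t − t⁻¹) and 48(t − t⁻¹). Hence tr(Ad s ∘ ad e) = −20. By (2.2),

−7 = tr(h | 𝔤) = 14 − 20 − κ(e, s·e).

**The value of P₁.** Apply Lemma 4.1 with j = 1. The left side is (t² + 1)²⁸ = t⁴. The factors of the product are as follows.

| l | 0 | −1 | 2 | −2 | 3 and −3 together |
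|---|---|---|---|---|---|
| factor | (t−1)¹² = 1 | (t−t⁻¹)¹² = 3⁶ | (t−t²)⁶ = 1 | (2t)⁶ = 2⁶ | (t+1)⁸ = 3⁴t⁴ |

So 1 = 2⁶·3¹⁰·P₁(e).

**The value of P₀.** Lemma 4.1 gives only P₀², and we need the sign. Let Ψ be the set of the 28 weights μ of V with (μ, λ + α) > 0. These are the weights of V₁, V₂, V₃ and the six weights ±εᵢ + α/2 with i ≤ 3. Writing [μ] for μ in multiplicative notation, put

Δ = ∏_{μ∈Ψ} ([μ/2] − [−μ/2]).

Half the sum of Ψ is 3(λ + α)/2, which lies in the weight lattice. So Δ is a regular function on T.

The Weyl group acts on Δ through a sign character. The reflection in α changes the sign of exactly six factors and permutes the others. All reflections are conjugate, so Δ is invariant. By (R1) it extends to a class function on G, and Δ(g)² = det(1 − g | V).

Let ζ² = i. At σ₀, each factor of Δ is ζ − ζ⁻¹ = ζ³ − ζ⁻³, whose square is −2. Thus

(5.1) Δ(h) = Δ(σ₀) = 2¹⁴.

At s, the 22 factors coming from V₁, V₂, V₃ have product

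(t + t⁻¹ − 2)⁶ (t² + t⁻² − 2)³ (t³ + t⁻³ − 2)² = −432.

By Lemmas 3.2 and 4.1 and the irreducibility of Ō, we have

(5.2) Δ(s(1 + e′)) = ±432·P₀(e′) for all e′ ∈ Ō,

with a constant sign. We determine it from the lowest-order homogeneous term of Δ at s, viewed as a polynomial on 𝔤.

The map G × L → G, (g, l) ↦ g s l g⁻¹, has surjective differential at (1, 1), and the pullback of Δ depends only on l. So the lowest-order term has the form e′ ↦ f(e′₀), where f is the lowest-order term of l ↦ Δ(sl) at 1.

The polynomial f is L-invariant, and the conjugates of Lie T are dense in 𝔤₀. So f is nonzero on Lie T and can be read off from the product formula for Δ. If A has eigenvalues ±xᵢ and Y has eigenvalues ±y, this gives

f = −432 ∏ᵢ (y + xᵢ)(y − xᵢ) = 432 ∏ᵢ (xᵢ² − y²).

Hence Δ(s(1 + ze′)) = 432·P₀(e′)·z⁶ + O(z⁷), and the sign in (5.2) is +. By (5.1), P₀(e) = 2¹⁴/432 = 2¹⁰/27. ∎

## 6. Generation

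Let Rⱼ = 1 + k(s^j·e) for 0 ≤ j ≤ 5. These root subgroups generate a closed connected subgroup H, which is normalized by Γ.

**Lemma 6.1.** *H = G.*

*Proof.* Let Γ₀ ⊂ H be the normal closure of r in Γ. The group Γ/Γ₀ is generated by the common image of s and h. Now s has order 6, and the order of h is 4 times a power of p. So |Γ/Γ₀| ≤ 2. It follows that s² ∈ H, and that −1 ∈ H, since −1 is a power of h² = −u².

Next, C = Z_G(H)° is abelian. Indeed, conjugation by s gives an automorphism θ of C with θ² = 1. Its fixed points lie in the finite group Z_G(Γ). So the map x ↦ x⁻¹θ(x) is dominant. Since θ inverts every element of its image, θ is inversion on C.

Suppose H ≠ G. Then H⟨s⟩ lies in a maximal closed subgroup 𝓜 of positive dimension. By Theorem B, 𝓜 is not parabolic, so 𝓜° appears in (R4).

By Proposition 5.1, R₀ and R₁ generate a root subgroup 𝓙 ≅ SL₂. Let δ be its coroot with weight 2 on e. The largest weight of δ on 𝔤 is 2, with weight space ke.

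Consider a simple factor of 𝓜° on whose Lie algebra δ has only the weights 0, ±1. In the adjoint group of this factor, δ(−1) and δ have the same connected centralizer. As δ(−1) is central in 𝓙, the image of 𝓙 centralizes the image of δ, and is therefore trivial. Consequently 𝓙 lies in a single simple factor H₁ of 𝓜°, and e is a root vector of H₁.

Both 𝓙 and s𝓙s⁻¹ contain R₁. So s normalizes H₁, and H ⊂ H₁. Any other simple factor of 𝓜° would lie in the abelian group C. By (R4), H₁ therefore has type A₁, A₂, D₄, E₆ or A₇.

- In type A₁ we have H = 𝓙, whose centralizer contains a group of type D₆. This is impossible, as C is abelian.
- In types A₂, D₄ and E₆, the centre of H₁ has odd order. This contradicts −1 ∈ H.
- In type A₇, the module V is the sum of two non-isomorphic irreducible H₁-modules, which are interchanged by the outer automorphisms. If s interchanged them, its eigenvalues 1 and −1 would have equal multiplicities. These multiplicities are 12 and 8. So s acts on H₁ by an inner automorphism, and s ∈ H₁ because H₁ has maximal rank.

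  A lift of s to SL₈ has scalar sixth power, so it has an eigenspace of dimension at least 2. The element r lifts to a transvection. The two lifts thus have a common eigenvector. So Γ lies in a proper parabolic subgroup of H₁, and hence of G. This contradicts Theorem B. ∎

The next argument uses the geometry of root subgroups, in the tradition of Thompson's quadratic pairs and Cooperstein's work on subgroups generated by root elements. It needs none of their classification results.

**Proposition 6.2.** *Γ = G^F. In particular, Z_G(Γ) = {±1}.*

*Proof.* Let E = 𝔽ₚ^×·(Γ·e). Then E ⊂ O^F and 1 + E ⊂ Γ. By (2.2), the k-span of E is stable under ad a for all a ∈ E. So it is stable under H = G, and E spans 𝔤.

Join two elements of E when they are opposite. The connected component of e contains s·e and 𝔽ₚ^×e, so it is stable under r, s and scalars. Hence the graph is connected.

If a, b ∈ E are opposite, then 1 + a and 1 + b generate SL₂(p). So E contains the nonzero rational points of all p + 1 rational nilpotent lines of the corresponding 𝔰𝔩₂. These lines form a conic. A nonzero linear form on 𝔰𝔩₂ vanishes on at most two of them, and any three of them span 𝔰𝔩₂.

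Suppose e, a, b, b′ is a path in the graph. Since p + 1 > 4, some point of the conic through a and b is opposite to both e and b′. By induction on path length, every b ∈ E is opposite to some a ∈ E that is opposite to e. At least three points of the conic through a and b are opposite to e, and b lies in their span. So *the elements of E opposite to e span 𝔤.*

Put f = s·e, so κ(e, f) = 1. Grade 𝔤 = ⊕𝔤(j) by δ. Let U be the unipotent radical with Lie algebra 𝔤(1) ⊕ 𝔤(2). Its centre is R₀, and U/R₀ ≅ 𝔤(1). It acts simply transitively on {f′ ∈ O : κ(e, f′) = 1}.

Let f′ ∈ E satisfy κ(e, f′) = 1, and write f′ = g·f with g ∈ U^F. Let z = δ(−1). Then z ∈ ⟨1 + e, 1 + f⟩ and gzg⁻¹ ∈ ⟨1 + e, 1 + f′⟩, so both lie in Γ. Since z inverts U/R₀, we have gzg⁻¹z ∈ g²R₀^F. As R₀^F ⊂ Γ and p is odd, g ∈ Γ.

If v ∈ 𝔤(1) is the image of g, then the 𝔤(−1)-component of f′ is [v, f]. The elements f′ span 𝔤, and dim 𝔤(1) = dim 𝔤(−1). So the vectors v span 𝔤(1) over k. Being F-fixed, they span 𝔤(1)^F over 𝔽ₚ. Hence U^F ⊂ Γ.

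Interchanging e and f shows that Γ also contains the rational points of the opposite unipotent radical. These two groups generate a noncentral normal subgroup of the quasisimple group G^F. So Γ = G^F. The last assertion follows because G^F is irreducible on V. ∎

## 7. A spinor norm

**Proposition 7.1.** *There is c ∈ G^F with csc⁻¹ = s⁻¹ and crc⁻¹ = r⁻¹.*

*Proof.* The product s⁻¹r⁻¹ is conjugate to h⁻¹. So (s⁻¹, r⁻¹) satisfies the conditions of Theorem B for t and σ₀, and an element c with the required properties exists in G. By Proposition 6.2 it is unique up to sign. Thus

c² = ±1,  F(c) = ±c.

We must prove that F(c) = c.

**Step 1: reduction to SO(W).** The element c normalizes L and inverts λ, so it lies in K. Write c = c₁c₂ with c₁ ∈ Spin(W) and c₂ ∈ SL₂. Let γ ∈ SO(W) be the image of c₁.

Since λ(−1) = s³, the map F preserves K and its two factors. Every 𝔽ₚ-form of Spin₁₂ comes from a quadratic form. So W has an 𝔽ₚ-structure, as a quadratic space, that induces F on Spin(W).

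The operator X = X(e) is rational. So are the subspaces W₁ and W₂, which are the kernel and image of s − 1 on W. The map F preserves the unordered pair {Π⁺, Π⁻} of eigenspaces of s on W₂.

The isometry γ anticommutes with X, preserves W₁ and W₂, and interchanges Π⁺ and Π⁻. Also γ² = ±1 and F(γ) = ±γ. If γ² = −1, then (w, γw′) would be a nondegenerate alternating form on the 3-dimensional space Π⁺. So γ² = 1, and this form is symmetric.

**Step 2: γ is rational.** Consider any data (Π⁺, Π⁻, γ, D) on W₂ of the following kind: complementary maximal isotropic subspaces, an isometric involution interchanging them, and an element D ∈ 𝔰𝔬(W₂) anticommuting with that involution.

Choose an orthonormal basis of Π⁺ for the form (w, γw′). This identifies the data with a standard model:

W₂ = Λ²k⁴ with the wedge pairing,  Π⁺ = Λ²k³,  Π⁻ = k³ ∧ v₄,  γ = the Hodge star.

Here v₄ is the fourth basis vector of k⁴. The identification is unique up to {±1} × SO₃.

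The Hodge star conjugates M ∈ 𝔰𝔩₄ to −Mᵀ. So D corresponds to a symmetric matrix

$$M=\begin{pmatrix}N&v\\ v^{T}&-\operatorname{tr}N\end{pmatrix}.$$

Define η(Π⁺, Π⁻, γ, D) = det(v, Nv, N²v). This is invariant under {±1} × SO₃, so it is well defined. It has three properties.

(a) *Replacing γ by −γ changes the sign of η.* Take ζ with ζ⁴ = −1. The element ζ·diag(1, 1, 1, −1) of SL₄ preserves Π^± and conjugates γ to −γ. It fixes N and sends v to −v.

(b) *Interchanging Π⁺ and Π⁻ does not change η.* The isometry γ interchanges them and sends D to −D, and η is homogeneous of degree 6 in D.

(c) *η² = ∏ⱼ det(nⱼ − M).* By density and SO₃-invariance, it suffices to check this for diagonal N. If v has coordinates b₁, b₂, b₃, then det(nⱼ − M) = −bⱼ² ∏_{l≠j}(nⱼ − n_l). The product over j is the square of b₁b₂b₃ ∏_{j<l}(nⱼ − n_l), which is η².

For our data, k⁴ is the half-spin module on which λ has weights 1, 1, 1, −3, namely Σ₂. So (c) gives η² = P₁(e). By Proposition 5.1 this is a nonzero square in 𝔽ₚ, so η ∈ 𝔽ₚ^×. Applying F and using (b),

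η = η^p = η(FΠ⁺, FΠ⁻, F(γ), D) = η(Π⁺, Π⁻, F(γ), D).

By (a), F(γ) ≠ −γ. Hence F(γ) = γ.

**Step 3: γ has trivial spinor norm.** For a nondegenerate quadratic space over 𝔽ₚ, write det for its Gram determinant modulo squares. Let Wᵢ^± be the eigenspaces of γ on Wᵢ. They are rational by Step 2.

The spaces W₂^± have dimension 3, and D interchanges them. So D² has eigenvalues x₁², x₂², x₃² on each. Since P₀(e) ≠ 0, equation (3.1) shows that B is invertible. As B anticommutes with γ, it maps W₂⁺ isomorphically onto W₁⁻. By (3.1) again,

det W₁⁻ = P₀(e)·det W₂⁺.

The (−1)-eigenspace of γ on W therefore has dimension 6 and determinant

det W₁⁻ · det W₂⁻ = P₀(e)·det W₂.

On W₂, the rational operator s − s⁻¹ is skew-adjoint. Its eigenvalues are ±√−3, each three times, so its determinant is 27. Its product with the Gram matrix is alternating, and so has square determinant. Hence det W₂ = 27 modulo squares. By Proposition 5.1,

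P₀(e)·det W₂ = 2¹⁰,

which is a square.

Take a rational orthogonal basis w₁, …, w₆ of the (−1)-eigenspace. In the Clifford algebra, the two lifts of γ to Spin(W) are

± w₁⋯w₆ / √(∏ᵢ (wᵢ, wᵢ)).

Both are rational, so F(c₁) = c₁.

Since SL₂ acts trivially on V_odd, the elements c and F(c) act identically on V_odd. Thus F(c) ≠ −c, and F(c) = c. ∎

## 8. Proof of Theorem A

Recall that Z_G(σ) ≅ SL₈/{±1} has centre ⟨σ⟩, and that u is regular unipotent in it. Therefore

(8.1) Z_G(h) = ⟨σ⟩ × U_h,

where U_h is connected and unipotent.

**Lemma 8.1.** *In G^F, the element h is conjugate to σu^a for every integer a prime to p. It is also conjugate to −h.*

*Proof.* The unique Borel subgroup of Z_G(σ) containing u is F-stable. Let U′ be its unipotent radical, and choose an F-stable maximal torus in it.

Half the sum of the positive coroots is a cocharacter ρ of SL₈/{±1}, given by

ρ(a) = ±diag(a^{7/2}, a^{5/2}, …, a^{−7/2}).

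It is defined over 𝔽ₚ, because F preserves the set of positive roots. For a ∈ 𝔽ₚ^×, the regular unipotent elements ρ(a)uρ(a)⁻¹ and u^a agree modulo [U′, U′].

The U′-class of a regular unipotent element is closed and has the same dimension as [U′, U′]. So it is a full coset of [U′, U′]. The two elements are thus U′-conjugate. Their centralizers in U′ are connected, so they are conjugate under (U′)^F by Lang's theorem. This proves the first assertion.

By Proposition 7.1, h is G^F-conjugate to s⁻¹r⁻¹, and hence to h⁻¹ = −σu⁻¹. By the first assertion, this is G^F-conjugate to −h. ∎

Let S = G^F/{±1} = E₇(p). Let C₁, C₂, C₃ be the S-classes of the images of s, r, h⁻¹. These images have product 1, and they generate S by Proposition 6.2.

**The classes are rational.** The elements s and s⁻¹ are G-conjugate and have connected centralizer, so they are G^F-conjugate. The same holds for the nontrivial powers of r: they are root elements, and Z_G(r) is the derived group of a parabolic subgroup. Finally, if a is prime to 2p, then h^a = ±σu^a, which is G^F-conjugate to h by Lemma 8.1.

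**The triple is rigid.** Take any triple in C₁ × C₂ × C₃ with product 1. Lift its first two entries to G^F-conjugates s′ of s and r′ of r. Then s′r′ is G^F-conjugate to h or −h, and hence to h by Lemma 8.1. After conjugating by G^F, we may assume s′r′ = h.

By Theorem B, there is g ∈ G with gsg⁻¹ = s′ and grg⁻¹ = r′. Both pairs are F-fixed, so

g⁻¹F(g) ∈ Z_G(Γ) = {±1}.

Also g centralizes h. By (8.1) and F(σ) = σ, the element g⁻¹F(g) is unipotent. It must therefore equal 1, so g ∈ G^F.

Thus the triples with product 1 form a single S-orbit, and each generates S. By (R5), E₇(p) is the Galois group of a regular extension of ℚ(z). Hilbert's irreducibility theorem then realizes it over every number field. ∎
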